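\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}

\begin{document}

\title{Commutation of maximal regular flows\\
and the Frobenius theorem for Sobolev vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we extend to the DiPerna--Lions theory the classical fact that vector fields with
vanishing Lie bracket have commuting flows. More precisely, we prove that the maximal regular flows of
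$a\in W^{1,p}_\loc$ and $b\in W^{1,q}_\loc$ commute, in any dimension, if $[a,b]=0$, the divergences are
locally bounded from below, and $1/p+1/q\le 1$. No differentiability of the flows is assumed.
The condition on the exponents is optimal. In particular, for bounded divergence-free fields of class
$W^{1,p}_\loc$, the bracket determines commutation exactly when $p\ge2$. We deduce Sobolev versions of the
Frobenius theorem and of the integration theorem for Lie algebras of vector fields.
\end{abstract}

\tableofcontents

\section{Introduction}

Given two smooth vector fields $a$ and $b$, with flows $X$ and $Y$, the condition
$[a,b]:=\nabla b\,a-\nabla a\,b=0$ implies
\begin{equation}\label{eq:comm}
X(t,Y(s,x))=Y(s,X(t,x)).
\end{equation}
This identity is the basis of the Frobenius theorem and of the passage from Lie algebras to group actions.
It remains true for Lipschitz fields whose bracket vanishes almost everywhere \cite{RS}, and Frobenius
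theorems are known for Lipschitz and log-Lipschitz plane fields \cite{Si,Yao}. On the other hand, the theory of
DiPerna and Lions \cite{DL}, extended by Ambrosio \cite{Am}, gives a meaning to both sides of
\eqref{eq:comm} for Sobolev fields with bounded divergence. The purpose of this paper is to decide when the
identity holds in that class.

The question was studied by Colombo and Tione \cite{CT} and by Rigoni and Trevisan \cite{RT}.
The former characterize commutation by the vanishing of the bracket together with a weak differentiability
property of the flows themselves. The latter prove \eqref{eq:comm} when one field is Sobolev and the
other is Lipschitz, and show that it can fail for fields which are merely differentiable almost everywhere.
In the plane more is known, thanks to the Hamiltonian structure; see \cite{Ma,RZ}. To our knowledge, it has remained
open in general dimension whether $[a,b]=0$ alone is sufficient for two Sobolev fields, even for two bounded
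divergence-free fields belonging to every $W^{1,p}$ with $p<\infty$.

Given an open set $\Omega\subset\R^d$, we consider fields $a\in W^{1,p}_\loc(\Omega;\R^d)$ and
$b\in W^{1,q}_\loc(\Omega;\R^d)$ whose divergences are locally bounded from below, with
\begin{equation}\label{eq:pq}
1<p,q<\infty,\qquad \frac1p+\frac1q\le1 .
\end{equation}
By the local theory of Ambrosio, Colombo and Figalli \cite{ACF}, they have unique maximal regular flows.
We prove in Theorem~\ref{thm:main} that, if $[a,b]=0$, then \eqref{eq:comm} holds at almost every $x$ for which the surface
$$
[0,s]\times[0,t]\ni(s',t')\mapsto X(t',Y(s',x))
$$
stays in a compact subset of $\Omega$. This is the hypothesis that is needed for smooth fields as well. We also prove that
almost every point satisfies it when $s$ and $t$ are small. In $\R^d$, under standard global bounds, the flows
commute for all times (Corollary~\ref{cor:global}).

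Condition \eqref{eq:pq} cannot be relaxed. Whenever $1/p+1/q>1$, Proposition~\ref{prop:example} gives
divergence-free fields with vanishing bracket whose flows do not commute, and for $p=q<2$ these fields are bounded.
Thus the additional hypothesis of \cite{CT} is automatic for $p\ge2$ and cannot be removed for $p<2$.
The example is an area-preserving version of Nelson's construction on a branched cover of the plane; see
\cite{Ne} and \cite[Section VIII.5]{ReS}.

Let us describe the proof. We regularize the fields, so that the bracket becomes $O(\eps)$ in $L^1$, and we cut
the rectangle of times into small cells. The errors produced by the cells add up to $O(\eps)$, but each of them
is then amplified by the flows. The estimate of Crippa and De Lellis \cite{CDL} bounds the amplification by
$e^\lambda$ only outside a set of measure $\lambda^{-p}$, which is too large to be discarded once for each cell.
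We therefore merge the cells two at a time, so that an error of generation $k$ only has to be moved along a side of generation $k$.
There are $2^k$ cells in this generation, and we choose their sides of order $2^{-k/p}$ and at most $2^{-k/q}$. With this
choice, the \emph{largest} logarithmic amplification in generation $k$ tends to zero in $L^1$ as $k\to\infty$.
Only $O(|\log\eps|)$ generations are needed, so the total amplification is $\eps^{-o(1)}$.
The subdivision is inspired by Kolmogorov's continuity criterion and by the sewing lemma \cite{FPM}.

The argument involves arbitrarily long compositions of the two flows, and a cut-off of the fields would destroy both the
bracket condition and the bounds on the divergence. Here we rely on the main idea of \cite{ACF}: the fields are left untouched,
the trajectories are stopped at the boundary of a compact region, and the compression of Lebesgue measure is controlled only up to that
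time. This control is stable under composition, and it is also enough to show that very few of our compositions reach the boundary.
These estimates are carried out in Section~\ref{sec:small}, and the commutation theorem is proved in Section~\ref{sec:main}.

Finally, in Section~\ref{sec:further} we discuss global commutation and the optimality of \eqref{eq:pq}. We also construct
integral manifolds through almost every point for commuting frames of class $W^{1,2}$, and we integrate
Lie algebras of such fields.

\section{Notation and preliminary results}

We write $|E|$ for the Lebesgue measure of $E\subset\R^d$, and we fix Borel representatives of all functions.
The exponents $p,q$ satisfy \eqref{eq:pq}, except in Proposition~\ref{prop:example} and in the remark following it. We set
$$
\kappa:=1+1/d,\qquad \bar p:=\kappa p,\qquad \bar q:=\kappa q,
$$
so that $W^{1,p}\subset L^{\bar p}$ and $W^{1,q}\subset L^{\bar q}$, both locally and in $\R^d$.
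Our assumptions on the fields are the following:
\begin{itemize}
\item[(A)] $a\in W^{1,p}_\loc(\Omega;\R^d)$ and $b\in W^{1,q}_\loc(\Omega;\R^d)$;
\item[(B)] for every $\Omega'\Subset\Omega$ there is $L\ge0$ such that $\dv a\ge-L$ and $\dv b\ge -L$ a.e.\ in $\Omega'$;
\item[(C)] $[a,b]=0$ a.e.\ in $\Omega$.
\end{itemize}

Let $A\Subset\Omega$ be open. We add to $A$ an isolated point $\dagger$, which stands for the trajectories that have left $A$.
Maps $P:A\to A\cup\{\dagger\}$ are extended by $P(\dagger)=\dagger$, and functions $f$ on $A$ by $f(\dagger)=0$.
Compositions are denoted by juxtaposition. We say that a Borel map $P$ has \emph{compression} $C$ if
$$
\int_A f(Px)\,dx\le C\int_Af(x)\,dx\qquad\text{for all Borel } f\ge0 .
$$
Compressions multiply under composition, and the preimage of a null set under such a map is null.
Convergence in measure of $P_n$ to $P$ on a set $E\subset\{P\ne\dagger\}$ includes the requirement that
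$|E\cap\{P_n=\dagger\}|\to0$.

We use the following form of \cite[Theorems 5.7, 6.1, 6.2 and Corollary 6.4]{ACF}. The uniqueness property for the continuity
equation which is assumed there holds for Sobolev fields by \cite{DL}.

\begin{theorem}[Maximal regular flow, \cite{ACF}]\label{thm:acf}
Let $c\in W^{1,1}_\loc(\Omega;\R^d)$ have divergence locally bounded from below. There exist Borel maps
$T_Z:\Omega\to(0,\infty]$ and $Z(t,x)\in\Omega$, defined for $0\le t<T_Z(x)$, with the following properties.
\begin{itemize}
\item[(i)] For a.e.\ $x$, $Z(\cdot,x)$ is a locally absolutely continuous integral curve of $c$ starting at $x$. If
$T_Z(x)<\infty$, this curve is not contained in a compact subset of $\Omega$.
\item[(ii)] For $A\Subset\Omega$ open and $x\in A$, define the \emph{killed flow}
$$
Z_tx:=\begin{cases}Z(t,x)&\text{if $t<T_Z(x)$ and $Z([0,t],x)\subset A$,}\\ \dagger&\text{otherwise.}\end{cases}
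$$
If $\dv c\ge-L$ in a neighborhood of $\overline A$, with $L\ge0$, then $Z_t$ has compression $e^{Lt}$.
\end{itemize}
These properties determine $T_Z$ and $Z$ for a.e.\ $x$. In addition:
\begin{itemize}
\item[(iii)] for all $t,t'\ge0$ we have $Z_{t+t'}=Z_{t'}Z_t$ a.e.\ in $A$;
\item[(iv)] if smooth fields $c_\eps$ converge to $c$ in $L^1$ in a neighborhood of $\overline A$, and $\dv c_\eps\ge-L$ there,
then their killed flows at time $t$ converge to $Z_t$ in measure on $\{Z_t\ne\dagger\}$.
\end{itemize}
\end{theorem}

From now on $X$ and $Y$ are the maximal regular flows of $a$ and $b$, and $X_t$, $Y_s$ are the flows killed outside the set
$A$ under consideration. Notice that $\int_0^\tau|c|(Z_ty)\,dt$ is the length of the trajectory up to time $\tau$ or up to its exit
from $A$, whichever comes first. Hence, for a.e.\ $y\in A$ (for every $y$ if $c$ is smooth),
\begin{equation}\label{eq:survive}
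\int_0^\tau|c|(Z_ty)\,dt<\dist(y,\partial A)\qquad\Longrightarrow\qquad Z_\tau y\ne\dagger .
\end{equation}

\begin{lemma}[Convergence of compositions]\label{lem:comp}
Let $P_n$ and $P$ have uniformly bounded compression, and let $P_n\to P$ in measure on $E\subset\{P\ne\dagger\}$.
\begin{itemize}
\item[(i)] For every $f\in L^1(A)$ we have $f\circ P_n\to f\circ P$ in $L^1(E)$.
\item[(ii)] If $Q_n\to Q$ in measure on $\{Q\ne\dagger\}$, then $Q_nP_n\to QP$ in measure on $E\cap\{QP\ne\dagger\}$.
\end{itemize}
\end{lemma}
\begin{proof}
Statement (i) is clear for $f\in C_c(A)$, and follows in general by density and the compression bound.
For (ii), set $F=\{Q\ne\dagger\}$. Applying (i) to $1_F$ and to the components of $1_FQ$, we see that $QP_n\to QP$ in measure on
$E\cap\{QP\neq\dagger\}$. Given $\eta>0$, let $F_n$ be the set of $y\in F$ such that $Q_ny=\dagger$ or $|Q_ny-Qy|>\eta$.
Then $|F_n|\to0$, hence $|P_n^{-1}(F_n)|\to0$, and the conclusion follows.
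\end{proof}

\begin{lemma}[Maximum over a family of trajectories]\label{lem:max}
Let $\mathcal P$ be a finite family of maps, and let $Z_t$ be a killed flow such that $Z_tP$ has compression $C$ for all
$P\in\mathcal P$ and $t\in[0,\tau]$. Then, for $f\ge0$ and $1\le r<\infty$,
$$
\Bigl\|\max_{P\in\mathcal P}\int_0^\tau f(Z_tP\,\cdot)\,dt\Bigr\|_{L^r(A)}\le (C\,\#\mathcal P)^{1/r}\,\tau\,\|f\|_{L^r(A)} .
$$
\end{lemma}
\begin{proof}
By H\"older's inequality, the $r$-th power of the maximum is at most
$\tau^{r-1}\sum_P\int_0^\tau f^r(Z_tPx)\,dt$. It suffices to integrate in $x$.
\end{proof}

\section{Rectangles, hitting times, commutation at small scales}\label{sec:small}

In this section we fix an open set $A\Subset\Omega$, a compact set $K\subset A$, and $\delta>0$, $L\geq 0$ such that
\begin{equation}\label{eq:setting}
\dist(K,\partial A)>2\delta,\qquad \dv a\ge-L\ \text{ and }\ \dv b\ge-L\quad\text{in a neighborhood of }\overline A .
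\end{equation}
For $\sigma,\tau>0$ we define the set where commutation fails,
$$
N(\sigma,\tau):=K\setminus\{x:\ X_\tau Y_\sigma x=Y_\sigma X_\tau x\ne\dagger\},
$$
and the quantity
$$
\omega(\sigma,\tau):=\Bigl(\frac{\tau\|a\|_{L^{\bar p}(A)}}{\delta}\Bigr)^{\bar p}
+\Bigl(\frac{\sigma\|b\|_{L^{\bar q}(A)}}{\delta}\Bigr)^{\bar q}.
$$
The rectangle $[0,\sigma]\times[0,\tau]$ will be divided into $2^k$ cells with sides
\begin{equation}\label{eq:sides}
\sigma_k:=2^{\lfloor k/p\rfloor-k}\sigma,\qquad \tau_k:=2^{-\lfloor k/p\rfloor}\tau\qquad (k\ge0).
\end{equation}
In passing from $k$ to $k+1$ exactly one side is halved, and \eqref{eq:pq} gives
\begin{equation}\label{eq:sizes}
\sigma_k\tau_k=2^{-k}\sigma\tau,\qquad \sigma_k\le2^{-k/q}\sigma,\qquad\tau_k\le2^{1-k/p}\tau .
\end{equation}
In particular
\begin{equation}\label{eq:omegak}
\omega(\sigma_k,\tau_k)\le2^{\bar p}\,2^{-\kappa k}\omega(\sigma,\tau).
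\end{equation}
Since $\kappa>1$, the next result says that a cell is bad on a set whose measure is much smaller than the area of the cell.

\begin{proposition}[Commutation on small rectangles]\label{prop:small}
Assume (A), (B), (C) and \eqref{eq:setting}. Then
$$
|N(\sigma,\tau)|\le C\,\omega(\sigma,\tau),
$$
where $C$ depends only on $d,p,q$ and on an upper bound for $L(\sigma+\tau)$.
\end{proposition}

\begin{proof}
The letter $C$ denotes constants as in the statement. The letter $C'$ denotes constants which may depend on all the data, but not on the
parameters $\eps$, $k$, $H$ below.

\step{Step 1: regularization.}
Take $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\overline A$, and a standard mollifier $\rho_\eps$ supported in $B_\eps$. Set
$a_\eps=(\chi a)*\rho_\eps$ and $b_\eps=(\chi b)*\rho_\eps$. For small $\eps$ their divergences are at least $-L$ in a fixed neighborhood
of $\overline A$. Let $\Phi_t$ and $\Psi_s$ be their flows, killed outside $A$. They are semigroups, with compressions $e^{Lt}$ and $e^{Ls}$.
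We omit the dependence on $\eps$ from the notation for the flows and for the objects built from them.

For $x\in A$ and small $\eps$,
$$
\bigl(\nabla b_\eps\,a_\eps-(\nabla b\,a)*\rho_\eps\bigr)(x)
=\int\rho_\eps(z)\,\nabla b(x-z)\bigl(a_\eps(x)-a(x-z)\bigr)\,dz ,
$$
and $\|a_\eps-a(\cdot-z)\|_{L^p(A)}\le2\eps\|\nabla(\chi a)\|_{L^p}$ for $|z|\le\eps$. The same holds with $a$ and $b$ exchanged.
By (C), \eqref{eq:pq} and H\"older's inequality we obtain
\begin{equation}\label{eq:bracket}
\|[a_\eps,b_\eps]\|_{L^1(A)}\le C'\eps .
\end{equation}
We also have
\begin{equation}\label{eq:Lambda}
\Lambda_\eps:=\|a_\eps\|_\infty+\|b_\eps\|_\infty+\|\nabla a_\eps\|_\infty+\|\nabla b_\eps\|_\infty\le C'\eps^{-d}.
\end{equation}

Since $p>1$, there is $g\in L^p(\R^d)$ such that $|\chi a(y)-\chi a(y')|\le(g(y)+g(y'))|y-y'|$ for $y,y'$ outside a null set
\cite{Ha}. We mollify this inequality and bound $g*\rho_\eps$ by a multiple of the maximal function of $g$. This gives
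$g_a\in L^p(\R^d)$, \emph{independent of $\eps$}, such that
$$
|a_\eps(y)-a_\eps(y')|\le\bigl(g_a(y)+g_a(y')\bigr)|y-y'|\qquad\text{for all }y,y' .
$$
Hence, if neither $\Phi_ty$ nor $\Phi_ty'$ is $\dagger$,
\begin{equation}\label{eq:gronwall}
|\Phi_ty-\Phi_ty'|\le|y-y'|\exp\Bigl(\int_0^tg_a(\Phi_ry)+g_a(\Phi_ry')\,dr\Bigr).
\end{equation}
The analogous estimate holds for $\Psi$, with a function $g_b\in L^q(\R^d)$.

\step{Step 2: the cells and their sides.}
We define lists $\mathcal P_k$ of $2^k$ maps, starting from $\mathcal P_0=\{\mathrm{id}\}$. Let $W_k=\Phi_{\tau_{k+1}}$ if
$\tau_{k+1}=\tau_k/2$, and let $W_k=\Psi_{\sigma_{k+1}}$ otherwise. Then $\mathcal P_{k+1}$ consists of the maps $P$ and $W_kP$, with
$P\in\mathcal P_k$. By induction, each $P\in\mathcal P_k$ is a composition in which $\Phi$ acts for a total time at most
$\tau-\tau_k$, and $\Psi$ for a total time at most $\sigma-\sigma_k$. Therefore
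\begin{equation}\label{eq:compression}
\Phi_t\Psi_sP\ \text{ and }\ \Psi_s\Phi_tP\ \text{ have compression }e^{L(\sigma+\tau)}
\end{equation}
for all $P\in\mathcal P_k$, $s\le\sigma_k$ and $t\le\tau_k$.

Given $x$, we call the points $Px$, $P\in\mathcal P_k$, the \emph{base points} of generation $k$. A base point $y$ has four
\emph{sides}: the trajectories of $\Phi$ of duration $\tau_k$ starting from $y$ and from $\Psi_{\sigma_k}y$, and the trajectories of
$\Psi$ of duration $\sigma_k$ starting from $y$ and from $\Phi_{\tau_k}y$. For nonnegative $f,h$ we set
\begin{align*}
I_k[f,h](y)&:=\int_0^{\tau_k}f(\Phi_ty)+f(\Phi_t\Psi_{\sigma_k}y)\,dt
+\int_0^{\sigma_k}h(\Psi_sy)+h(\Psi_s\Phi_{\tau_k}y)\,ds,\\
M_k[f,h](x)&:=\max_{P\in\mathcal P_k}I_k[f,h](Px).
\end{align*}
The functional $M_k$ is subadditive in $(f,h)$. By Lemma~\ref{lem:max} and \eqref{eq:compression},
\begin{equation}\label{eq:Mk}
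\|M_k[f,0]\|_{L^r(A)}\le C2^{k/r}\tau_k\|f\|_{L^r(A)},\qquad
\|M_k[0,h]\|_{L^r(A)}\le C2^{k/r}\sigma_k\|h\|_{L^r(A)} .
\end{equation}

We first use these estimates to control the lengths of the sides. Let
$$
\lambda_k:=M_k[|a_\eps|,|b_\eps|],\qquad G_\eps:=\Bigl\{x\in K:\ \sum_{k\ge0}\lambda_k(x)\le\delta\Bigr\}.
$$
By \eqref{eq:sizes} we have $\sum_k2^{k/\bar p}\tau_k\le C\tau$ and $\sum_k2^{k/\bar q}\sigma_k\le C\sigma$.
We apply the first inequality in \eqref{eq:Mk} with $r=\bar p$ and the second with $r=\bar q$, sum over $k$, and use Chebyshev's inequality.
Since $a_\eps\to a$ in $L^{\bar p}(A)$ and $b_\eps\to b$ in $L^{\bar q}(A)$, we get
\begin{equation}\label{eq:G}
\limsup_{\eps\to0}|K\setminus G_\eps|\le C\,\omega(\sigma,\tau).
\end{equation}
If $x\in G_\eps$, no side of any generation is killed, and the sides of generation $k$ lie within distance
$\sum_{i\le k}\lambda_i(x)\le\delta$ of $x$. This follows by induction from \eqref{eq:survive}, because every base point of
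generation $k+1$ lies on a side of generation $k$.

Next we set $\Gamma_k:=M_k[g_a,g_b]$, and we claim that
\begin{equation}\label{eq:gamma}
\gamma_k:=\sup_{\eps}\|\Gamma_k\|_{L^1(A)}\longrightarrow0\qquad\text{as }k\to\infty,
\end{equation}
the supremum being taken over all sufficiently small $\eps$. Indeed, for $H>0$ we have $g_a\le H+(g_a-H)_+$, and likewise for $g_b$.
The sequences $2^{k/p}\tau_k$ and $2^{k/q}\sigma_k$ are bounded. So \eqref{eq:Mk}, with $r=p$ and $r=q$, gives
$$
\gamma_k\le C'H(\sigma_k+\tau_k)+C'\|(g_a-H)_+\|_{L^p}+C'\|(g_b-H)_+\|_{L^q}.
$$
We let first $k\to\infty$ and then $H\to\infty$.

\step{Step 3: merging two cells.}
Fix $x\in G_\eps$. For a base point $y$ of generation $k$, put
$$
D_k(y):=|\Phi_{\tau_k}\Psi_{\sigma_k}y-\Psi_{\sigma_k}\Phi_{\tau_k}y|,\qquad y':=W_ky .
$$
We show that
\begin{equation}\label{eq:merge}
D_k(y)\le e^{\Gamma_k(x)+\Gamma_{k+1}(x)}D_{k+1}(y)+D_{k+1}(y').
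\end{equation}
By symmetry we may assume that the side $\tau_k$ is the one being halved. Write $s=\sigma_k=\sigma_{k+1}$ and $t=\tau_{k+1}$,
so that $y'=\Phi_ty$. Then
$$
D_k(y)\le\bigl|\Phi_t(\Phi_t\Psi_sy)-\Phi_t(\Psi_sy')\bigr|+\bigl|\Phi_t\Psi_sy'-\Psi_s\Phi_ty'\bigr| .
$$
The last term is $D_{k+1}(y')$. The points $\Phi_t\Psi_sy$ and $\Psi_sy'=\Psi_s\Phi_ty$ are at distance $D_{k+1}(y)$.
The $\Phi$-trajectory of duration $t$ issuing from the first point is half of a side of $y$ in generation $k$.
The one issuing from the second point is a side of $y'$ in generation $k+1$. Thus \eqref{eq:merge} follows from \eqref{eq:gronwall}.

Iterating \eqref{eq:merge}, we obtain for every $n$
\begin{equation}\label{eq:tree}
D_0(x)\le\exp\Bigl(2\sum_{k=0}^n\Gamma_k(x)\Bigr)\sum_{P\in\mathcal P_n}D_n(Px)\qquad\text{for all }x\in G_\eps .
\end{equation}

\step{Step 4: the last generation.}
Let $n=n(\eps)$ be the least integer such that $\Lambda_\eps(\sigma_n+\tau_n)\le\min\{\delta,1\}$. By \eqref{eq:sizes} and
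\eqref{eq:Lambda}, $n\le C'|\log\eps|$ for small $\eps$. If $x\in G_\eps$ and $P\in\mathcal P_n$, then $\dist(Px,\partial A)>\delta$.
Hence $\Phi_t\Psi_sPx$ is not killed for $s\le\sigma_n$ and $t\le\tau_n$, and Lemma~\ref{lem:smooth} in the Appendix gives
$$
D_n(Px)\le e\int_0^{\sigma_n}\!\!\int_0^{\tau_n}\bigl|[a_\eps,b_\eps]\bigr|(\Phi_t\Psi_sPx)\,dt\,ds .
$$
By \eqref{eq:compression}, \eqref{eq:sizes} and \eqref{eq:bracket},
$$
\int_{G_\eps}\sum_{P\in\mathcal P_n}D_n(Px)\,dx\le C\,2^n\sigma_n\tau_n\|[a_\eps,b_\eps]\|_{L^1(A)}\le C'\eps .
$$
So the last sum in \eqref{eq:tree} is at most $\eps^{1/2}$ outside a subset of $G_\eps$ of measure $C'\eps^{1/2}$.
The exponential is at most $\eps^{-1/4}$ outside a set of measure
$$
\frac{8}{|\log\eps|}\sum_{k\le C'|\log\eps|}\gamma_k ,
$$
which tends to zero by \eqref{eq:gamma}. We have proved that
\begin{equation}\label{eq:defect}
\lim_{\eps\to0}\bigl|\{x\in G_\eps:\ D_0(x)>\eps^{1/4}\}\bigr|=0 .
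\end{equation}

\step{Step 5: conclusion.}
Let $K'$ be the set of $x\in K$ such that neither $X_\tau Y_\sigma x$ nor $Y_\sigma X_\tau x$ is $\dagger$.
We apply Lemma~\ref{lem:max} and \eqref{eq:survive} to the four sides of generation $0$, built now with $X$ and $Y$.
As in Step 2, this gives $|K\setminus K'|\le C\omega(\sigma,\tau)$.

By Theorem~\ref{thm:acf}(iv) and Lemma~\ref{lem:comp}(ii), $\Phi_\tau\Psi_\sigma\to X_\tau Y_\sigma$ and
$\Psi_\sigma\Phi_\tau\to Y_\sigma X_\tau$ in measure on $K'$. Hence \eqref{eq:G} and \eqref{eq:defect} imply that, for every $\eta>0$,
$$
\bigl|\{x\in K':\ |X_\tau Y_\sigma x-Y_\sigma X_\tau x|>\eta\}\bigr|\le C\,\omega(\sigma,\tau).
$$
Letting $\eta\to0$ completes the proof.
\end{proof}

\section{Commutation of the maximal regular flows}\label{sec:main}

A Sobolev flow is defined only almost everywhere, and a surface may meet the exceptional set along some of its lines. We therefore
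express the classical hypothesis on the surface $X(t,Y(s,x))$ in the following way.

\begin{definition}[Confined points]\label{def:confined}
Let $S,T>0$ and let $K\subset\Omega$ be compact. Set
$$
K_X:=\{y:\ T_X(y)>T,\ X([0,T],y)\subset K\},\qquad K_Y:=\{x:\ T_Y(x)>S,\ Y([0,S],x)\subset K\}.
$$
The set of \emph{confined points} is
$$
E(S,T,K):=\{x\in K_Y:\ Y(s,x)\in K_X\ \text{ for a.e. }s\in[0,S]\}.
$$
\end{definition}

By Fubini's theorem and the compression bound, this set is measurable and is determined by $a$ and $b$ up to a null set.
It increases when $S$ or $T$ decreases.

\begin{lemma}\label{lem:everys}
For a measurable set $B\subset K_Y$, the function $\varphi(s):=|\{x\in B:\ Y(s,x)\notin K_X\}|$ is continuous on $[0,S]$. Consequently,
the following are equivalent: $|B\setminus E(S,T,K)|=0$; $\varphi$ vanishes on a dense set; $\varphi$ vanishes identically.
\end{lemma}
\begin{proof}
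Choose an open set $A$ with $K\subset A\Subset\Omega$. If $s_n\to s$ in $[0,S]$, then $Y_{s_n}\to Y_s$ a.e.\ in $B$. Continuity follows from
Lemma~\ref{lem:comp}(i) with $f=1_{K_X}$. By Fubini's theorem, the first condition means that $\varphi=0$ a.e.
\end{proof}

\begin{theorem}[Commutation]\label{thm:main}
Assume \eqref{eq:pq}, (A), (B) and (C), and let $S,T>0$.
\begin{itemize}
\item[(a)] Let $K\subset\Omega$ be compact, $s\in[0,S]$ and $t\in[0,T]$. For a.e.\ $x\in E(S,T,K)$, both sides of
$$
X(t,Y(s,x))=Y(s,X(t,x))
$$
are defined, and the identity holds.
\item[(b)] Let $K_0\subset\Omega$ be compact and $\delta>0$. Assume that $A:=\{\dist(\cdot,K_0)<5\delta\}\Subset\Omega$, set
$K:=\{\dist(\cdot,K_0)\le2\delta\}$, and let $L$ be as in \eqref{eq:setting}. Then
$$
|K_0\setminus E(S,T,K)|\le C\,\omega(S,T),
$$
where $C$ depends only on $d,p,q$ and on an upper bound for $L(S+T)$.
\end{itemize}
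In particular, a.e.\ point of $\Omega$ is confined in some compact set when $S$ and $T$ are small enough, depending on the point.
\end{theorem}

\begin{proof}
In case (a) we choose $A$, $\delta$ and $L$ satisfying \eqref{eq:setting}. In case (b) this condition holds by construction.
Let $\sigma_k,\tau_k$ be given by \eqref{eq:sides}, with $\sigma=S$ and $\tau=T$. Only countably many compositions of the flows will be
considered. After discarding a null set of points $x$, we may therefore use the semigroup property and \eqref{eq:survive} at all the points that occur.

\step{Step 1: grids.}
The grid of generation $k$ issuing from $x$ consists of the points
$$
x^k_{ij}:=X_{j\tau_k}Y_{i\sigma_k}x,\qquad 0\le i\le S/\sigma_k,\quad0\le j\le T/\tau_k .
$$
There are at most $4\cdot2^k$ of them, and each map $x\mapsto x^k_{ij}$ has compression $e^{L(S+T)}$. Let $F_k$ be the set of $x\in A$ such that
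some $x^k_{ij}$ belongs to $N(\sigma_k,\tau_k)$. Proposition~\ref{prop:small} and \eqref{eq:omegak} give
\begin{equation}\label{eq:Fk}
|F_k|\le C\,2^{-(\kappa-1)k}\omega(S,T).
\end{equation}
Suppose that $x\notin F_k$ and that, for some $i<S/\sigma_k$, all the points $x^k_{ij}$ belong to $K$. Then
\begin{equation}\label{eq:column}
Y_{\sigma_k}x^k_{ij}=x^k_{i+1,j}\qquad\text{for all }0\le j\le T/\tau_k .
\end{equation}
For $j=0$ this is the semigroup property. If it holds for $j<T/\tau_k$, then, since $x^k_{ij}\in K\setminus N(\sigma_k,\tau_k)$,
$$
Y_{\sigma_k}x^k_{i,j+1}=Y_{\sigma_k}X_{\tau_k}x^k_{ij}=X_{\tau_k}Y_{\sigma_k}x^k_{ij}=X_{\tau_k}x^k_{i+1,j}=x^k_{i+1,j+1}.
$$

\step{Step 2: proof of (a).}
By monotonicity of the confined sets it suffices to treat $(s,t)=(S,T)$; the cases $s=0$ and $t=0$ follow from Lemma~\ref{lem:everys} and
from the definition. By the same lemma, for a.e.\ $x\in E(S,T,K)$ all the points of all the grids belong to $K$. If in addition $x\notin F_k$, we apply
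\eqref{eq:column} with $j=T/\tau_k$ and $i=0,1,\dots,S/\sigma_k-1$. This gives $Y_SX_Tx=X_TY_Sx\in K$. Since $|F_k|\to0$, (a) follows.

\step{Step 3: proof of (b).}
Set
$$
\mu_k(x):=\max_{i,j}\Bigl(\int_0^{\tau_k}|a|(X_tx^k_{ij})\,dt+\int_0^{\sigma_k}|b|(Y_sx^k_{ij})\,ds\Bigr),
$$
and let $B$ be the set of $x\in K_0\setminus\bigcup_kF_k$ such that $\sum_k\mu_k(x)\le\delta$. By Lemma~\ref{lem:max}, used as in the proof of
\eqref{eq:G}, and by \eqref{eq:Fk}, we have $|K_0\setminus B|\le C\omega(S,T)$.

Let $x\in B$. We claim that no point of the grid of generation $k$ is $\dagger$, and that all of them lie within distance
$2\sum_{m\le k}\mu_m(x)$ of $x$, hence in $K$. For $k=0$ this follows from \eqref{eq:survive}. Assume it for $k$, and notice that the grid of
generation $k+1$ contains that of generation $k$. If $\tau_k$ is halved, every new point has the form $X_{\tau_{k+1}}y$, with $y$ an old point.
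If $\sigma_k$ is halved, we apply \eqref{eq:column} in generation $k+1$ to the old columns, which lie in $K$. It shows that every new point has the form
$Y_{\sigma_{k+1}}y$, with $y$ an old point. In both cases, by \eqref{eq:survive}, the new point is not $\dagger$ and lies within distance $\mu_{k+1}(x)$ of $y$.
This proves the claim.

Since trajectories are continuous and $\sigma_k,\tau_k\to0$, we deduce that $x\in K_Y$, and that $Y(s,x)\in K_X$ for every $s$ of the form $i\sigma_k$.
Lemma~\ref{lem:everys} now gives $|B\setminus E(S,T,K)|=0$, which proves (b).

The last assertion follows by letting $S,T\to0$ in (b) and exhausting $\Omega$ by compact sets.
\end{proof}

\section{Further properties implied by bounds on the fields}\label{sec:further}

\subsection{Global commutation and optimality of the exponents}

\begin{corollary}[Global commutation]\label{cor:global}
Let $\Omega=\R^d$, and assume \eqref{eq:pq}, (A), (B) and (C). Suppose that one of the following conditions holds:
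\begin{itemize}
\item[(i)] $|a(x)|+|b(x)|\le M(1+|x|)$ for some constant $M$;
\item[(ii)] $a\in W^{1,p}(\R^d;\R^d)$, $b\in W^{1,q}(\R^d;\R^d)$, and their divergences are bounded from below in $\R^d$.
\end{itemize}
Then, for all $s,t\ge0$, both sides of \eqref{eq:comm} are defined and equal for a.e.\ $x\in\R^d$.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}(a), it suffices to show that, given $S$ and $T$, a.e.\ point is confined in some ball.
In case (i) this follows from Gronwall's lemma and Theorem~\ref{thm:acf}(i). In case (ii) we have $a\in L^{\bar p}(\R^d)$ and
$b\in L^{\bar q}(\R^d)$, and $L$ is independent of $A$. So we can let $\delta\to\infty$ in Theorem~\ref{thm:main}(b).
\end{proof}

When \eqref{eq:pq} fails, the surface $X(t,Y(s,x))$ can have a branch point, as the next example shows.

\begin{proposition}\label{prop:example}
Let $d\ge2$ and $1<p,q<\infty$, with $1/p+1/q>1$. There exist divergence-free fields $a\in W^{1,p}_\loc(\R^d;\R^d)$ and
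$b\in W^{1,q}_\loc(\R^d;\R^d)$ such that $|a||\nabla b|+|b||\nabla a|\in L^1_\loc$ and $[a,b]=0$, and a compact set $K$ such that
$$
X(1,Y(1,x))\ne Y(1,X(1,x))
$$
on a subset of $E(1,1,K)$ of positive measure. Both flows are global and preserve Lebesgue measure. If $p,q<2$, the fields can be chosen bounded.
\end{proposition}
\begin{proof}
It suffices to treat $d=2$, since we can add variables on which the fields do not depend. Choose $\alpha,\beta>0$ with
$$
\alpha+\beta=2,\qquad \alpha p<2,\qquad\beta q<2 .
$$
If $p,q<2$ we take $\alpha=\beta=1$. Let $\psi:\R\to\R$ be the smooth increasing function defined by
$$
\theta=\frac12\int_0^{\psi(\theta)}\bigl(\alpha\cos^2u+\beta\sin^2u\bigr)\,du .
$$
Then $\psi(\theta+\pi)=\psi(\theta)+2\pi$. In polar coordinates, set
$$
\phi(r,\theta):=\frac1{\sqrt2}\bigl(r^\alpha\cos\psi(\theta),\ r^\beta\sin\psi(\theta)\bigr),\qquad\phi(0):=0 .
$$
The map $\phi$ is continuous and proper. Its restriction to $\R^2\setminus\{0\}$ is a smooth two-sheeted covering of $\R^2\setminus\{0\}$,
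with $\phi(-x)=\phi(x)$, and
$$
\det\nabla\phi=\tfrac12\,r^{\alpha+\beta-2}\,\psi'\,(\alpha\cos^2\psi+\beta\sin^2\psi)=1 .
$$
We define
$$
a:=(\nabla\phi)^{-1}e_1=(\partial_2\phi_2,-\partial_1\phi_2),\qquad
b:=(\nabla\phi)^{-1}e_2=(-\partial_2\phi_1,\partial_1\phi_1).
$$
These fields are divergence-free in $\R^2$. Away from the origin they are smooth and, being pull-backs of $e_1$ and $e_2$, they satisfy $[a,b]=0$.
They are homogeneous of degrees $1-\alpha>-1$ and $1-\beta>-1$. Hence their distributional gradients are functions, homogeneous of degrees $-\alpha$ and $-\beta$.
It follows that $a\in W^{1,p}_\loc$, $b\in W^{1,q}_\loc$, and $|a||\nabla b|+|b||\nabla a|\le C/|x|$. The fields are bounded if $\alpha=\beta=1$.

If $\phi_2(x)\neq0$, the line $t\mapsto\phi(x)+te_1$ has a lift starting at $x$, which is a global integral curve of $a$. The resulting flow
preserves Lebesgue measure, so it coincides with $X$ by uniqueness. Likewise, $Y$ is obtained by lifting vertical lines.

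Let $\phi(x)\in(-1,0)^2$ and $K=\phi^{-1}([-1,1]^2)$. Then $x\in E(1,1,K)$. The boundary of the square $\phi(x)+[0,1]^2$ winds once around the origin.
Therefore the lifts of its two halves end at the two different preimages of $\phi(x)+(1,1)$, that is,
$X(1,Y(1,x))=-Y(1,X(1,x))\ne0$.
\end{proof}

\begin{remark}
If $1/p+1/q=1$, the choice $\alpha=2/p$, $\beta=2/q$ gives the same failure with $\nabla a$ in weak $L^p$ and $\nabla b$ in weak $L^q$.
Thus \eqref{eq:gamma} really uses the strong spaces. Moreover, in $\Omega=\R^2\setminus\{0\}$ the fields of the example are smooth and almost all their
trajectories are global. Hence confinement cannot be replaced, in Theorem~\ref{thm:main}(a), by the existence of almost every trajectory.
The example is discontinuous at the origin, and we make no claim about continuous fields when \eqref{eq:pq} fails.
\end{remark}

\subsection{Integral manifolds and group actions}

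We now take $p=q=2$. Since commutation is checked on pairs of fields, this exponent suffices whatever the number of fields is.

\begin{theorem}[Frobenius theorem]\label{thm:frob}
Let $a_1,\dots,a_n\in W^{1,2}_\loc(\Omega;\R^d)$ satisfy $|a_i|\le M$, $\dv a_i\in L^\infty_\loc(\Omega)$ and $[a_i,a_j]=0$ a.e.
Let $\Omega'\Subset\Omega$ be open, let $r>0$ satisfy $(n+3)Mr<\dist(\Omega',\partial\Omega)$, and set $Q=(-r,r)^n$.
Then for a.e.\ $x\in\Omega'$ there is a Lipschitz map $U_x:Q\to\Omega$ such that
$$
U_x(0)=x,\qquad\partial_iU_x=a_i(U_x)\quad\text{a.e.\ in }Q,\quad i=1,\dots,n .
$$
Moreover, the maps $x\mapsto U_x(y)$ push Lebesgue measure on $\Omega'$ to measures whose densities are bounded uniformly in $y\in Q$.
\end{theorem}
\begin{proof}
Take an open set $A\Subset\Omega$ containing the closed $(n+3)Mr$-neighborhood of $\Omega'$. Let $X^i_t$ be the killed flow of $a_i$ for $t\ge0$, and the
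killed flow of $-a_i$ at time $|t|$ for $t<0$. Since speeds are at most $M$, all the compositions and rectangles used below stay in that neighborhood.
At the points involved, $X^i_tX^i_{t'}=X^i_{t+t'}$ holds a.e. For times of the same sign this is Theorem~\ref{thm:acf}(iii). For times of opposite signs, it follows from the
identity for smooth flows by Theorem~\ref{thm:acf}(iv) and Lemma~\ref{lem:comp}(ii).

Set $\Theta_y:=X^1_{y_1}\cdots X^n_{y_n}$. Theorem~\ref{thm:main}(a), applied to the pairs $\pm a_i,\pm a_j$, gives
\begin{equation}\label{eq:theta}
\Theta_{y+te_i}=X^i_t\Theta_y\quad\text{a.e.\ in }\Omega',\qquad\text{whenever }y,\ y+te_i\in Q .
\end{equation}
Hence, for fixed $y,y'\in Q$, we have $|\Theta_yx-\Theta_{y'}x|\le M\sum_i|y_i-y_i'|$ for a.e.\ $x$. For a.e.\ $x$, the restriction of
$y\mapsto\Theta_yx$ to rational points therefore extends to a Lipschitz map $U_x$. The same inequality shows that, for each $y\in Q$, $U_x(y)=\Theta_yx$ for a.e.\ $x$.
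This gives the bound on the densities.

Now fix $y$ and $i$. Using \eqref{eq:theta} for rational $t$, and then continuity, we see that $t\mapsto U_x(y+te_i)$ is an integral curve of $a_i$ for a.e.\ $x$.
The differential equations follow by Fubini's theorem.
\end{proof}

\begin{remark}
Write the points of $\R^d$ as $(y,z)\in\R^n\times\R^{d-n}$. Consider a field of $n$-planes spanned by $a_i=(e_i,u_i)$, with
$u_i\in W^{1,2}_\loc\cap L^\infty$ and $\dv_zu_i\in L^\infty_\loc$. The first $n$ components of $[a_i,a_j]$ vanish, so this plane field is involutive a.e.\ exactly when $[a_i,a_j]=0$.
In that case Theorem~\ref{thm:frob} provides, through almost every point, an $n$-dimensional Lipschitz graph which is tangent to the plane field at almost all of its points.
\end{remark}

The last result extends the theorem of Lie and Palais \cite{Pa} to Sobolev fields.

\begin{corollary}[Integration of Lie algebras]
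Let $G$ be a connected and simply connected Lie group, with Lie algebra $\mathfrak g$. Let
$\mathfrak g\ni\xi\mapsto a_\xi\in W^{1,2}_\loc\cap L^\infty(\R^d;\R^d)$ be linear, with $\dv a_\xi\in L^\infty(\R^d)$ and
$[a_\xi,a_\eta]=a_{[\xi,\eta]}$ a.e. Then there exist Borel maps $R_g:\R^d\to\R^d$, $g\in G$, each with bounded compression, such that
$R_{gg'}=R_{g'}\circ R_g$ a.e., and $R_{\exp\xi}$ is the flow of $a_\xi$ at time $1$.
\end{corollary}
\begin{proof}
Call a smooth curve $c:\R\to G$ admissible if it is constant on $(-\infty,1/4]$ and on $[3/4,\infty)$. Let $H[c]$ be the time-one map of the
DiPerna--Lions flow \cite{DL} of the time-dependent field $a_{c^{-1}\dot c}$. By uniqueness, $H[c]$ is invariant under left translations and increasing
reparametrizations of $c$, and concatenation of curves corresponds to composition of maps. It is thus enough to show that $H[c_0]=H[c_1]$ a.e.\ whenever $c_0$ and $c_1$ have the same endpoints.
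We then define $R_g$ by means of any admissible curve from the identity to $g$.

Since $G$ is simply connected, there is a smooth map $c:\R^2\to G$ such that the curves $c(s,\cdot)$ are admissible, have the same endpoints, and equal
$c_0$ for $s\le1/4$ and $c_1$ for $s\ge3/4$. The functions $\xi=c^{-1}\partial_tc$ and $\eta=c^{-1}\partial_sc$ satisfy the Maurer--Cartan equation
$\partial_t\eta-\partial_s\xi+[\xi,\eta]=0$. Consequently, the fields
$$
\tilde a(s,t,x):=(0,1,a_{\xi(s,t)}(x)),\qquad\tilde b(s,t,x):=(1,0,a_{\eta(s,t)}(x))
$$
have vanishing bracket in $\R^{2+d}$, and Corollary~\ref{cor:global}(i) applies to them.

Consider initial points with $|s|,|t|<1/4$. By uniqueness, the time-one flow of $\tilde a$ acts on $x$ as $H[c_0]$ at level $s$, and as $H[c_1]$ at level $s+1$.
The flow of $\tilde b$ does not move $x$ at the levels $t$ and $t+1$, because $\eta$ vanishes there. Commutation of the two time-one maps gives $H[c_0]=H[c_1]$ a.e.
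\end{proof}

\section*{Appendix: On the commutator of two smooth flows}
\addcontentsline{toc}{section}{Appendix: On the commutator of two smooth flows}
\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

For completeness we prove the classical estimate used in Step 4 of the proof of Proposition~\ref{prop:small}.

\begin{lemma}\label{lem:smooth}
Let $u,v\in C_c^\infty(\R^d;\R^d)$ satisfy $|\nabla u|,|\nabla v|\le\Lambda$, and let $\Phi,\Psi$ be their flows in $\R^d$. Then, for $\sigma,\tau\ge0$,
$$
|\Phi_\tau\Psi_\sigma y-\Psi_\sigma\Phi_\tau y|\le e^{\Lambda(\sigma+\tau)}\int_0^\sigma\!\!\int_0^\tau\bigl|[u,v]\bigr|(\Phi_t\Psi_sy)\,dt\,ds .
$$
\end{lemma}
\begin{proof}
The vector $w(t,z):=\nabla\Phi_t(z)v(z)-v(\Phi_tz)$ vanishes at $t=0$ and solves
$$
\partial_tw=\nabla u(\Phi_tz)\,w-[u,v](\Phi_tz).
$$
Hence $|w(\tau,z)|\le e^{\Lambda\tau}\int_0^\tau|[u,v]|(\Phi_tz)\,dt$. The curve $\zeta(s):=\Psi_{\sigma-s}\Phi_\tau\Psi_sy$ joins
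$\Psi_\sigma\Phi_\tau y$ to $\Phi_\tau\Psi_\sigma y$. Since $\partial_r\Psi_r=\nabla\Psi_r\,v$, we have
$$
\zeta'(s)=\nabla\Psi_{\sigma-s}(\Phi_\tau\Psi_sy)\,w(\tau,\Psi_sy).
$$
We conclude by integrating in $s$ and using $|\nabla\Psi_{\sigma-s}|\le e^{\Lambda\sigma}$.
\end{proof}

\end{document}
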